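\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\AG}{A_\Gamma}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Cyl}{Cyl}

\title{The dimension of the outer automorphism group of a right-angled Artin group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

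\begin{abstract}
We give a closed formula for the virtual cohomological dimension of $\Out(\AG)$, valid for every finite graph $\G$. We construct a cocompact classifying space for proper actions of exactly this dimension, and a torsion-free nilpotent subgroup of exactly this Hirsch length. The same is done for the untwisted subgroup, where the nilpotent group is abelian. We deduce a conjecture of Day, Sale and Wade on relative automorphism groups, and answer a question of Charney, Crisp and Vogtmann on abelian subgroups in the two-dimensional case.
\end{abstract}

\maketitle

\section{Introduction}

A finite simplicial graph $\G$ with vertex set $V$ determines a right-angled Artin group $\AG$, whose generators are the vertices and whose relations say that adjacent vertices commute. Graphs without edges give free groups and complete graphs give free abelian groups. In these two cases the virtual cohomological dimension (vcd) of the outer automorphism group is visible from both sides. Each of $\Out(F_n)$ and $GL_n(\Z)$ acts properly and cocompactly on a contractible complex, of dimension $2n-3$ and $n(n-1)/2$ respectively \cite{CuV,Ash}, and each contains a nilpotent subgroup of that Hirsch length. In this paper we show that the same picture holds for every graph.

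Charney, Crisp and Vogtmann \cite{CCV} treated connected triangle-free graphs. They built a contractible space with a proper action of a finite index subgroup of $\Out(\AG)$, bounded the vcd above using a spine of this space, and bounded it below using abelian subgroups. They asked whether the vcd is always the largest rank of an abelian subgroup. The vcd was later shown to be finite for all graphs \cite{CV} and was computed for trees \cite{BuxCV}. Outer spaces are now known for the untwisted subgroup $U(\AG)$ \cite{CSV} and for the whole group \cite{BCV1}, and $\Out(\AG)$ is of type VF \cite{DW}. The closest work to ours is that of Day, Sale and Wade \cite{DSW}, who compute the vcd by a recursive algorithm. They ask for a closed formula, and conjecture that the vcd of $\Out(\AG)$, and of each of its relative versions, is attained by a polycyclic subgroup. For $U(\AG)$, Millard and Vogtmann \cite{MV} and Corrigan \cite{Cor1} match an abelian subgroup with a complex under hypotheses on $\G$. For symmetric automorphisms see \cite{Cor2,AGMP}.

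Our formula is a sum over certain subsets of $V$. For $S\subseteq V$ let $\lk(S)$ be the set of vertices adjacent to all of $S$. A component of $\G-S$ is \emph{full} if every vertex of $S$ has a neighbor in it. We call $S$ a \emph{separator} if $\lk(S)\neq\emptyset$ and $\G-S$ has at least two full components. The empty set is allowed, and there are at most $|V|^2$ separators. Let $k_S$ be the number of full components and $m_S$ the number of these that are single vertices. Put $\epsilon_S=1$ if $\lk(S)$ consists of just these $m_S$ vertices, and $\epsilon_S=0$ otherwise. Writing $\omega$ for the clique number, set
\[
c(S)=(k_S+m_S-2)\,\omega(\lk S)+\sum_{D\text{ full}}\omega(D\cap\lk S)-\epsilon_S .
\]
Let $t(\G)$ be the number of edges such that the star of one endpoint contains the star of the other, and let $n(\G)$ be the number of vertices which are not central in $\AG$. We prove in Theorem~\ref{main} that
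\begin{equation}\label{formula}
\vcd\Out(\AG)=t(\G)-n(\G)+\sum_{S\text{ separator}}c(S).
\end{equation}
We also prove that this number is the dimension of a cocompact classifying space for proper actions of $\Out(\AG)$, and the Hirsch length of an explicit torsion-free nilpotent subgroup. For $U(\AG)$ the same statements hold with the term $t(\G)$ omitted, and the subgroup is abelian.

It follows that $\Out(\AG)$ has finitely many conjugacy classes of finite subgroups. For a finite index subgroup of $U(\AG)$ this is due to Bregman, Charney and Vogtmann \cite{BCV2}. We also obtain the conjecture of Day, Sale and Wade for all relative groups (Corollary~\ref{relative}). The question of Charney, Crisp and Vogtmann turns out to have a positive answer except for stars, where the largest abelian rank is one less than the vcd (Theorem~\ref{twodim}).

The first part of the paper is algebraic. Following the method of restriction homomorphisms introduced in \cite{CCV} and developed in \cite{DW}, we filter $\Out(\AG)$ with one step for each separator. The second part is geometric. We show that every finite extension of a right-angled Artin group has a classifying space of the expected dimension, and use this to assemble one for $\Out(\AG)$. This space is put together from smaller ones, and we do not exhibit it as a retract of the outer space of \cite{BCV1}. The last section constructs the nilpotent subgroup.

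\section{Preliminaries}

\subsection{Special subgroups}
We identify subsets of $V$ with full subgraphs. For $\Delta\subseteq V$, the \emph{special subgroup} $A_\Delta$ is the subgroup generated by $\Delta$, and its conjugates are \emph{parabolic}. Put $\Delta^\perp=\bigcap_{v\in\Delta}\st(v)$ and $Z(\Delta)=\Delta\cap\Delta^\perp$, so that $\Delta^\perp=\lk(\Delta)\sqcup Z(\Delta)$. We use four standard facts; see \cite[Proposition 2.2]{CCV} and \cite{AM}.
\begin{enumerate}
\item[(P1)] $A_\Delta$ has centralizer $A_{\Delta^\perp}$ and normalizer $N(A_\Delta)=A_\Delta\times A_{\lk\Delta}$.
\item[(P2)] If $gA_\Delta g^{-1}\subseteq A_\Theta$, then $\Delta\subseteq\Theta$ and $g\in N(A_\Theta)N(A_\Delta)$.
\item[(P3)] A finite intersection of parabolic subgroups is parabolic.
\item[(P4)] A coset $gA_\Delta$ has a unique shortest element, which is obtained by deleting letters from a reduced word for $g$.
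\end{enumerate}

\subsection{Generators}
Write $x\le v$ if $\lk(x)\subseteq\st(v)$. This relation is transitive. By Laurence \cite{Lau}, $\Aut(\AG)$ is generated by graph symmetries, inversions, transvections and partial conjugations. A \emph{transvection} sends $x$ to $xv$ or $vx$, where $x\le v$ and $x\ne v$. It is a \emph{twist} if $x$ and $v$ are adjacent and a \emph{fold} otherwise. A \emph{partial conjugation} by $v$ conjugates a union $K$ of components of $\G-\st(v)$ by $v$. Replacing $K$ by the union of the other components inverts its outer class.

The \emph{untwisted subgroup} $U(\AG)\le\Out(\AG)$ is generated by all of these except the twists. Throughout, $G$ denotes either $\Out(\AG)$ or $U(\AG)$, and $G^0$ is the finite index normal subgroup obtained by omitting the graph symmetries. When $G=U(\AG)$, twists are to be left out of every list of generators below. We put $t_G=t(\G)$ in the first case and $t_G=0$ in the second, and
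\[
d_G=t_G-n(\G)+\sum_S c(S).
\]

An outer automorphism \emph{preserves} $A_\Delta$ if some representative maps $A_\Delta$ onto itself, and \emph{acts trivially} on $A_\Delta$ if some representative fixes it pointwise. A partial conjugation of $K$ by $v$ acts trivially on $A_\Delta$ if and only if $\Delta-\st(v)$ is contained in $K$ or disjoint from $K$ \cite[Lemma 2.2]{DW}. For families $\mathcal G,\mathcal H$ of special subgroups, $\Out(\AG;\mathcal G,\mathcal H^t)$ is the group preserving the members of $\mathcal G$ and acting trivially on those of $\mathcal H$. Its intersection with $\Out^0(\AG)$ is written $\Out^0(\AG;\mathcal G,\mathcal H^t)$.

\begin{theorem}[{\cite[Theorem D]{DW}}]\label{DW}
The group $\Out^0(\AG;\mathcal G,\mathcal H^t)$ is generated by the inversions, transvections and partial conjugations that it contains.
\end{theorem}

The subgroups $A_{\lk(\lk u)}$, $u\in V$, are preserved by all inversions, folds and partial conjugations, while a twist of $u$ does not preserve $A_{\lk(\lk u)}$. So $U^0(\AG)$ is the subgroup of $\Out^0(\AG)$ preserving this family, and the theorem applies to it.

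\subsection{Classifying spaces}
A \emph{model} for a group $E$ will mean a cocompact $E$-CW complex with finite stabilizers in which every finite subgroup has a contractible fixed set. A virtually polycyclic group has a model whose dimension is its Hirsch length \cite[Example 5.26]{Luck2}. The well-rounded retract is a model for $GL_n(\Z)$ of dimension $n(n-1)/2$ \cite{Ash}. Our tool for combining models is the following.

\begin{lemma}[L\"uck]\label{Luck}
Let $E$ act cellularly and cocompactly on a complex $Y$, so that each finite subgroup has a contractible fixed set. Assume that $Y$ is an $E$-CW complex or a polyhedral complex. If the stabilizer of each cell $\sigma$ has a model of dimension at most $d-\dim\sigma$, then $E$ has a model of dimension at most $d$.
\end{lemma}

In the polyhedral case one first subdivides, which replaces stabilizers by finite index subgroups. One then replaces each orbit of cells $E/E_\sigma\times\sigma$ by $E\times_{E_\sigma}(Y_\sigma\times\sigma)$, where $Y_\sigma$ is a model for $E_\sigma$; see the proofs of \cite[Theorems 3.1 and 3.2]{Luck1}.

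\subsection{The spine of a free product}\label{spine}
Suppose that $A_\La=A_{\La_1}*\dots*A_{\La_q}*F_m$ with $q+m\ge2$. The \emph{Fouxe-Rabinovitch group} $F\le\Out(A_\La)$ consists of the elements acting trivially on each $A_{\La_i}$. It is generated by inversions and transvections of the basis of $F_m$, together with conjugations of a single factor by a generator \cite{Gil,DW}.

Consider the minimal $A_\La$-trees with trivial edge stabilizers whose nontrivial vertex stabilizers are exactly the conjugates of the $A_{\La_i}$. Ordered by collapse, they form the \emph{spine} $\cK$ of the relative outer space, on which $F$ acts cocompactly \cite{GL1}. We need two facts about it.

First, a finite subgroup of $\Out(A_\La)$ permuting the conjugacy classes of the $A_{\La_i}$ has a contractible fixed set in $\cK$. Indeed, its preimage in $\Aut(A_\La)$ acts on one of these trees, by the relative Karrass--Pietrowski--Solitar theorem of Hensel and Kielak \cite{HK}. The nonempty fixed set in outer space is a deformation space for this preimage, and so is contractible \cite[Sections 6 and 8]{GL2}. Outer space retracts equivariantly onto $\cK$.

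Second, let $\sigma$ be a simplex of $\cK$. The elements of $F$ which stabilize $\sigma$ and act trivially on the quotient of its largest tree form a finite index subgroup $F_\sigma$ of the stabilizer. If $q\ge1$, then $F_\sigma\cong\prod_i A_{\La_i}^{v_i}/Z(A_{\La_i})$, with the centers embedded diagonally, where $v_i\ge1$ and $\sum(v_i-1)\le q+2m-2-\dim\sigma$ \cite[Section 3]{DSW}. Thus $F_\sigma$ is a right-angled Artin group, and the clique number $\omega(F_\sigma)$ of its graph satisfies
\begin{equation}\label{cell}
\dim\sigma+\omega(F_\sigma)\le(q+2m-2)\,\omega(\La)+\sum_i\big(\omega(\La_i)-|Z(\La_i)|\big).
\end{equation}
If $q=0$, then $F_\sigma$ is trivial and $\dim\sigma\le2m-3$ \cite{CuV}.

\section{Separators}

\subsection{Components and pieces}
For $C\subseteq V$ let $\partial C$ be the set of vertices outside $C$ with a neighbor in $C$, and let $\ov C=C\cup\partial C$. So a component $D$ of $\G-S$ is full when $\partial D=S$. A component is \emph{small} if it is a single vertex, and \emph{large} otherwise. Let $\cS$ be the set of separators.

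\begin{lemma}\label{sep}
\begin{enumerate}
\item If $C$ is a component of $\G-\st(v)$, then $\partial C\in\cS$ and $v\in\lk(\partial C)$.
\item If $S\in\cS$ and $v\in\lk(S)$, then $v$ lies in a full component of $\G-S$. The other full components are exactly the components of $\G-\st(v)$ with boundary $S$.
\item If $S\in\cS$ and $C$ is any component of $\G-S$, then $\partial C\in\cS$, and $C$ is a full component of $\G-\partial C$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have $\partial C\subseteq\lk(v)$, and both $C$ and the component containing $v$ are full components of $\G-\partial C$. If $v\in\lk(S)$, then the component of $\G-S$ containing $v$ is full. Any other component misses $\st(v)$ and has boundary in $\lk(v)$, so is a component of $\G-\st(v)$. This gives (2), and (3) follows from (1).
\end{proof}

\begin{lemma}\label{invariant}
Let $S\in\cS$, and let $\Delta$ be either $S$ or $\ov D$ for a large full component $D$. If $x\in\Delta$ and $x\le y$, then $y\in\Delta$. If $y\notin\Delta$, then $\Delta-\st(y)$ lies in one component of $\G-\st(y)$. Consequently $\Out^0(\AG)$ preserves $A_\Delta$.
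\end{lemma}

\begin{proof}
Each $x\in\ov D$ has a neighbor in $D$. If $x\le y$ this neighbor lies in $\st(y)$, so $y\in\ov D$. If $x\in S$, the same argument applies to two distinct full components, large or small, and gives $y\in S$. If $D$ is full and $y\notin\ov D$, then $D$ misses $\st(y)$, so $\ov D-\st(y)$ is connected. If $y\notin S$ there is such a $D$, and $S\subseteq\ov D$. The last statement is now immediate for each generator.
\end{proof}

The \emph{pieces} of a vertex $v$ are the following subsets of $V\cup V^{-1}$: the set $C\cup C^{-1}$ for each large component $C$ of $\G-\st(v)$, and the two sets $\{x\}$, $\{x^{-1}\}$ for each small component $C=\{x\}$. The \emph{boundary} of the piece is $\partial C$. For a union $P$ of pieces, let $(v,P)$ be the Whitehead automorphism
\[
x\mapsto v^{a}xv^{-b},\qquad a=1_P(x),\quad b=1_P(x^{-1}).
\]
It is a product of folds and partial conjugations. For fixed $v$ these automorphisms commute, and their product over all pieces is conjugation by $v$. A vertex has no pieces exactly when it is central. For $v\in\lk(S)$ let $p(v,S)$ be the number of pieces of $v$ with boundary $S$. By Lemma~\ref{sep}, this is $k_S+m_S-1$ if $v$ is in a large component of $\G-S$, and $k_S+m_S-2$ otherwise.

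\subsection{Restricting automorphisms to a separator}
Fix $S\in\cS$ and put $\La=\lk(S)$. For a full component $D$ put $\La_D=\La\cap D$, $\omega_D=\omega(\La_D)$ and $z_D=|Z(\La_D)|$. Call $D$ \emph{active} if $\La_D\neq\emptyset$ and \emph{passive} otherwise. Small full components are active. Thus
\begin{equation}\label{freeprod}
N(A_S)/A_S\cong A_\La=\Big(\mathop{\ast}_{D\text{ large, active}}A_{\La_D}\Big)*F_{m_S}.
\end{equation}
Let $F_S$ and $\cK_S$ be the Fouxe-Rabinovitch group and spine of this decomposition. If only one component is active, then $F_S$ is finite and we take $\cK_S$ to be a point.

Represent an element of $G^0$ by an automorphism $\phi$ with $\phi(A_S)=A_S$. It induces an automorphism $\bar\phi$ of $A_\La$. If $D$ is a large full component, then $A_{\ov D}$ is its own normalizer. So Lemma~\ref{invariant} and (P2) give $\phi(A_{\ov D})=g_DA_{\ov D}\,g_D^{-1}$ for some $g_D\in A_\La$, unique up to right multiplication by $A_{\La_D}$. Intersecting with $N(A_S)$ shows that $\bar\phi(A_{\La_D})=g_DA_{\La_D}g_D^{-1}$. Hence $G^0$ acts on $\cK_S$.

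When $D$ is passive, $g_D$ is unique. The tuples $(\alpha,(g_D)_{D\text{ passive}})$, with $\alpha\in\Aut(A_\La)$ and $g_D\in A_\La$, form a group under
\[
(\alpha,(g_D))\,(\alpha',(g_D'))=(\alpha\alpha',(\alpha(g_D')g_D)).
\]
Let $M_S$ be its quotient by the normal subgroup of tuples $(c_g,(g,\dots,g))$, where $c_g$ is conjugation by $g\in A_\La$. Then $\phi\mapsto(\bar\phi,(g_D))$ defines a homomorphism
\[
\rho_S\colon G^0\to M_S .
\]
Let $L_S$ be the kernel of $M_S\to\Out(A_\La)$, and let $M_S^0$ be the preimage of $F_S$. If there are $b$ passive components, then $L_S$ is trivial for $b=0$, and is $A_\La^b/Z(A_\La)$ otherwise. In both cases it is a right-angled Artin group with
\begin{equation}\label{LS}
\omega(L_S)=b\,\omega(\La)-|Z(\La)| .
\end{equation}

\subsection{The filtration}
For $v\in S^\perp$ and a full component $D$, let $\gamma_{v,D}$ conjugate the vertices of $D$ by $v$ and fix all others. This is the partial conjugation of $D-\st(v)$ by $v$. Let $R_S\le\Aut(\AG)$ be generated by the $\gamma_{v,D}$, together with the inversions and transvections of the vertices $x$ with $\lk(x)=S$. These vertices are the small full components, and $x\le v$ means $v\in S^\perp$.

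List the separators as $S_1,\dots,S_r$ in order of nondecreasing cardinality. Let $G_i\le G^0$ be generated by the images of $R_{S_1},\dots,R_{S_i}$, with $G_0=1$.

\begin{lemma}\label{normal}
Each $G_i$ is normal in $G^0$.
\end{lemma}

\begin{proof}
For $S\in\cS$, let $N_S$ consist of the elements of $G^0$ acting trivially on $A_S$ and on $A_{\ov C}$ for each large component $C$ of $\G-S$, full or not. By Lemmas~\ref{sep}(3) and \ref{invariant}, $N_S$ is normal. It contains the image of $R_S$. We show that it is generated by elements of the groups $R_{S'}$ with $S'\subseteq S$. It will follow that $G_i=N_{S_1}\cdots N_{S_i}$.

We use Theorem~\ref{DW}. An inversion or transvection in $N_S$ must move a small component $x$ of $\G-S$, and so lies in $R_{\lk(x)}$. Suppose that a partial conjugation of $K$ by $v$ lies in $N_S$. Passing to the inverse, we may assume $K\cap S=\emptyset$. If a component $C$ of $\G-S$ meets $K$, then $\ov C-\st(v)\subseteq K$. For large $C$ this holds by the definition of $N_S$, and for small $C$ it holds because $K$ is a union of components of $\G-\st(v)$. Hence $\partial C\subseteq\st(v)$. The partial conjugation is therefore a product of generators $\gamma_{v,C}$ of the groups $R_{\partial C}$.
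\end{proof}

\begin{lemma}\label{triangular}
If $S,S'\in\cS$ and $S\not\subseteq S'$, then $\rho_S(R_{S'})=1$.
\end{lemma}

\begin{proof}
For each generator of $R_{S'}$ it suffices to find a representative which fixes $\La=\lk(S)$ pointwise and maps $A_S$, and $A_{\ov D}$ for each large full component $D$ of $\G-S$, onto itself. An inversion or transvection of $x$ with $\lk(x)=S'$ has these properties, by Lemma~\ref{invariant} and because $x\notin\La$. So consider a generator $\gamma_{v,D'}$. If $v\in S$, it has these properties too.

Suppose $v\notin S\cup\La$. Choose $s\in S-\st(v)$, and take the representative which is a partial conjugation by $v^{\pm1}$ fixing $s$. It fixes $\La$, whose vertices are adjacent to $s$. By Lemma~\ref{invariant} it fixes $S$ and each $\ov D$ not containing $v$. It maps $A_{\ov D}$ onto itself if $v\in D$.

Finally suppose $v\in\La$. Choose $s\in S-S'$, and let $C$ be the component of $\G-S'$ containing $s$. Then $\La\subseteq C\cup S'$. A full component of $\G-S$ not containing $v$ misses $\st(v)\supseteq S'$ and contains a neighbor of $s$, so it lies in $C$. On $C\cup S'$, the generator is either the identity or conjugation by $v$. After composing with an inner automorphism in the second case, we have the required representative.
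\end{proof}

\begin{proposition}\label{step}
Let $S=S_i$. Then $\rho_S(G_{i-1})=1$ and $\rho_S(R_S)=M_S^0$. The group $B_i=(G_i\cap\ker\rho_S)/G_{i-1}$ is abelian. It is generated by the following elements of $R_S\cap\ker\rho_S$: the $\gamma_{v,D}$ with $v\in Z(S)\cup Z(\La_D)$, and the twists $x\mapsto xv$ with $\lk(x)=S$.
\end{proposition}

\begin{proof}
The first claim follows from Lemma~\ref{triangular}. Each $\phi\in R_S$ fixes $S$ and the non-full components, preserves $A_{S^\perp}=A_\La\times A_{Z(S)}$, and acts on each large full component $D$ as conjugation by some $h_D\in A_{S^\perp}$. So $\rho_S(R_S)\subseteq M_S^0$. Conversely, the $\gamma_{v,D}$ with $D$ passive map to generators of $L_S$, and the remaining generators of $R_S$ give all the generators of $F_S$.

Since $G_i=R_SG_{i-1}$, it remains to study $\phi\in R_S$ with $\rho_S(\phi)=1$. There is $g\in A_\La$ with $\bar\phi=c_g$ and $g_D=g$ for all passive $D$. For $v\in\La$ put $\gamma_v=\prod_{D\text{ full}}\gamma_{v,D}$. Up to an inner automorphism, $\gamma_v$ conjugates the non-full components by $v^{-1}$, so its class lies in $G_{i-1}$. The assignment $v\mapsto\gamma_v$ extends to a homomorphism $g\mapsto\gamma_g$, where $\gamma_g$ conjugates all full components by $g$.

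Replacing $\phi$ by $\gamma_g^{-1}\phi$, we may assume $g=1$. Then $h_D\in A_{Z(S)}$ for passive $D$. For large active $D$, the $A_\La$-coordinate of $h_D$ centralizes the free factor $A_{\La_D}$, so lies in $A_{Z(\La_D)}$. A small full component $x$ is sent into $xA_{Z(S)}$, and is fixed if $G=U(\AG)$. Thus $\phi$ is a product of the listed elements. These commute, because each fixes the multipliers $v$ of all the others, and multipliers acting on the same component commute.
\end{proof}

The last step of the filtration is linear. Let $X=\{x\in V:\lk(x)\notin\cS\}$. If $x\le v$ with $x,v$ distinct and nonadjacent, then $x\notin X$ by Lemma~\ref{sep}(1). On the other hand,
\begin{equation}\label{twistX}
\text{if $u\le v$ and $u,v$ are adjacent, then $v\in X$.}
\end{equation}
Otherwise a full component of $\G-\lk(v)$ other than $\{v\}$ would contain a neighbor of $u$, although it misses $\st(v)\supseteq\st(u)$. It follows that for $x\in X$ the set $\{y:x\le y\}$ is a clique contained in $X$. In particular, $G$ preserves the summand $\Z^X$ of $H_1(\AG)$.

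Let $T$ be generated by the inversions and transvections of vertices of $X$. The other inversions and transvections, and the partial conjugations of single components, lie in the groups $R_S$. So $G^0=G_rT$. The group $G_r$ acts trivially on $\Z^X$. The group $T$ acts faithfully on $\Z^X$, since it maps each $x\in X$ into the abelian group $\langle y:x\le y\rangle$ and fixes the other vertices. Therefore
\begin{equation}\label{top}
G^0/G_r\cong T\le GL(\Z^X).
\end{equation}
If $G=U(\AG)$ this group is finite. Otherwise it is the group of block triangular matrices determined by the preorder $\le$ on $X$. Write $t_G=t_X+t'$, where $t_X$ counts those edges of $t_G$ with both ends in $X$. By \eqref{twistX}, $t'$ is the number of twists $x\mapsto xv$ with $x\notin X$.

\begin{proposition}\label{ranks}
$\displaystyle\sum_i\rk B_i\le t'-n(\G)+\sum_{S\in\cS}\ \sum_{D\text{ full}}z_D$.
\end{proposition}

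\begin{proof}
Let $W_v\le G_r$ be the abelian group generated by the $(v,P)$ and the twists $x\mapsto xv$ with $x\notin X$. Each noncentral $v$ gives one relation, so
\[
\sum_v\rk W_v\le t'-n(\G)+\sum_S\sum_{v\in\lk S}p(v,S).
\]
Let $S=S_i$ and $W_v^i=W_v\cap G_i$. By Proposition~\ref{step}, $B_i$ is generated by the images of the groups $W_v^i\cap\ker\rho_S$. Hence
\[
\rk B_i\le\sum_v\big(\rk W_v^i-\rk W_v^{i-1}-\rk\rho_S(W_v^i)\big).
\]
We claim that if $v\in\La_D$, then $\rho_S(W_v^i)$ has rank at least $p(v,S)-1$, and at least $p(v,S)$ when $v\notin Z(\La_D)$. Summing over $i$ then proves the proposition.

The automorphisms $(v,P)$ with boundary $S$ lie in $R_S$. Suppose that $\phi=\prod(v,P)^{n_P}$ is killed by $\rho_S$, so that $\bar\phi=c_g$ and $g_{D'}=g$ for passive $D'$. Since $\phi$ fixes $\La_D$, we have $g\in A_{Z(\La_D)}$. For a piece $P$ coming from a passive component, this gives $v^{n_P}=g$ directly. For a piece coming from an active component, the same equation follows from normal forms in \eqref{freeprod}. So all the $n_P$ are equal, and they vanish unless $v\in Z(\La_D)$.
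\end{proof}

\section{Finite extensions of right-angled Artin groups}

In this section we prove the following theorem.

\begin{theorem}\label{finiteext}
A group $E$ containing $\AG$ as a normal subgroup of finite index has a model of dimension at most $\omega(\G)$.
\end{theorem}

Realization theorems for certain finite groups of untwisted automorphisms were proved in \cite{HK2,BCV2}. Here the finite group is arbitrary, but we ask only for a model. We induct on $|V|$. If $\G$ is complete, then $E$ is virtually abelian and the theorem is known. Otherwise, let $\cS_0\neq\emptyset$ be the set of separators which are minimal under inclusion. For $S\in\cS_0$, every component of $\G-S$ is full, by Lemma~\ref{sep}(3). We make $E$ act on a product of trees indexed by $\cS_0$, and then pass to an analogue of Guirardel's core \cite{Gui}.

\subsection{Trees}

\begin{lemma}\label{trees}
There are trees $T_S$, $S\in\cS_0$, and an action of $E$ on their disjoint union, with the following properties. The group $\AG$ acts on each $T_S$ cocompactly and without inversions. Its edge stabilizers are conjugates of $A_S$. Its vertex stabilizers are conjugates of $A_S$ or of $A_{\ov D}$, with $D$ a large component of $\G-S$. Each such $A_{\ov D}$ fixes a vertex $o_D$.
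\end{lemma}

\begin{proof}
By Lemma~\ref{invariant} and Laurence's theorem, $E$ permutes the conjugacy classes of the $A_S$, and compatibly those of the $A_{\ov D}$. It suffices to construct $T_S$ for one $S$ in each orbit, with an action of the stabilizer $E_S$ of the class of $A_S$, and then to induce up to $E$.

The group $\AG$ splits as a star of groups, with center $N(A_S)$, a leaf $A_{\ov D}$ for each large $D$, and edge groups $A_S\times A_{\La_D}$. By (P2), the Bass--Serre tree is the graph whose vertices are the conjugates of $A_S$ and of the $A_{\ov D}$, with edges given by inclusion. Hence $E_S$ acts on it.

The central vertex has stabilizer $N_E(A_S)$. The quotient $N_E(A_S)/A_S$ is a finite extension of $A_\La$ which permutes the conjugacy classes of the factors $A_{\La_D}$ in \eqref{freeprod}. So it acts on a tree $Y$ on which $A_\La$ acts cocompactly, with trivial edge stabilizers and with the conjugates of these factors as nontrivial vertex stabilizers. With at least two active components, this follows from Section~\ref{spine}. With one, take $Y$ to be a point or a line. Subdivide $Y$ to remove inversions.

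The stabilizer in $E_S$ of an edge at the central vertex is a finite extension of a conjugate of $A_S\times A_{\La_D}$, so it fixes a vertex of $Y$. We may therefore blow up the central vertices equivariantly into copies of $Y$. Now collapse the old edges that correspond to active components. Each of them has the same $\AG$-stabilizer as its endpoint in the copy of $Y$, so no new stabilizers appear. The result is $T_S$.
\end{proof}

Let $\Cyl_S$ be the subtree fixed by $A_S$. Its edges are those with stabilizer $A_S$, it contains each $o_D$, and $A_{\lk S}$ acts on it cocompactly. Each vertex of $\G$ either normalizes $A_S$ or fixes some $o_D$. Hence:
\begin{equation}\label{prefix}
\text{the union of the trees $u\Cyl_S$, over the prefixes $u$ of any word, is connected.}
\end{equation}

\subsection{Crossing}
The next dichotomy is familiar from the theory of minimal separators of graphs \cite{PS}.

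\begin{lemma}\label{cross}
Distinct $S,S'\in\cS_0$ satisfy exactly one of the following.
\begin{enumerate}
\item[(i)] There are large components $D$ of $\G-S$ and $D'$ of $\G-S'$ with $S'\subseteq\ov D$ and $S\subseteq\ov{D'}$. Every other component of $\G-S$ lies in $D'$.
\item[(ii)] $S'$ meets every component of $\G-S$, and $S$ meets every component of $\G-S'$. Moreover $\lk(S)\subseteq S'$ and $\lk(S')\subseteq S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $S'$ misses a component $C$ of $\G-S$. Then $\ov C-S'$ is connected and contains both $C$ and the nonempty set $S-S'$. So it lies in a large component $D'$ of $\G-S'$, and $S\subseteq\ov{D'}$. Now $S$ misses a component of $\G-S'$, so symmetrically $S'\subseteq\ov D$ for a large $D$. The first step applies to every $C\neq D$, which gives (i). Otherwise each separator meets all components of the complement of the other. A vertex of $\lk(S')$ is then adjacent to two components of $\G-S$, so lies in $S$, and symmetrically.
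\end{proof}

In case (ii), we call the subgroups $gA_Sg^{-1}$ and $gA_{S'}g^{-1}$ \emph{transverse}, for any $g\in\AG$. Edges of $T_S$ and $T_{S'}$ are \emph{transverse} if their stabilizers are.

Transversality is invariant under $\Aut(\AG)$. This is clear for graph symmetries. Inversions and transvections map both $A_S$ and $A_{S'}$ onto themselves, as do partial conjugations by a vertex $y\in S\cap S'$. If instead $y\notin S$, say, choose a component $D$ of $\G-S$ not containing $y$, and normalize the partial conjugation to fix the connected set $\ov D-\st(y)$. It then fixes $S$. It maps $A_{S'}$ onto itself if $y\in S'$. If $y\notin S'$ it fixes $S'$, by Lemma~\ref{invariant} and because $D$ meets $S'$.

To each conjugate $P'$ of $A_{S'}$ we attach a subtree $\Sigma_S(P')$ of $T_S$. In case (i) it is the unique vertex fixed by $P'$, so that $\Sigma_S(A_{S'})=\{o_D\}$. In case (ii) it is the union of the edges whose stabilizers are transverse to $P'$. Then $\Sigma_S(A_{S'})=N(A_{S'})\Cyl_S$, which is connected by \eqref{prefix}. These definitions are $E$-equivariant, and in both cases $\Sigma_S(gA_{S'}g^{-1})$ meets $g\Cyl_S$.

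\subsection{The core}
Call a vertex $x=(x_S)$ of $\prod_{S\in\cS_0}T_S$ \emph{admissible} if the following never happens: there are non-transverse edges $e\subset T_S$ and $e'\subset T_{S'}$, with $S\ne S'$ and stabilizers $P$ and $P'$, such that $e$ separates $x_S$ from $\Sigma_S(P')$ and $e'$ separates $x_{S'}$ from $\Sigma_{S'}(P)$. Note that $e$ is not an edge of $\Sigma_S(P')$, nor $e'$ of $\Sigma_{S'}(P)$. So each non-transverse pair of edges excludes one of the four quadrants that it determines.

\begin{lemma}\label{nonempty}
There is an admissible vertex.
\end{lemma}

\begin{proof}
Fix a maximal clique $K$. For $S\in\cS_0$, the set $K-S$ is nonempty because $\lk(S)\ne\emptyset$, and it lies in one component $C_S$ of $\G-S$. Let $x_S=o_{C_S}$ if $C_S$ is large, and let $x_S$ be any vertex of $\Cyl_S$ otherwise. In case (i) of Lemma~\ref{cross}, either $C_S=D$, or else $C_S\subseteq D'$ and so $C_{S'}=D'$. Thus $x_S=o_D$ or $x_{S'}=o_{D'}$.

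Suppose that $e,e'$ violate admissibility. Write $P=gA_Sg^{-1}$ and $P'=g'A_{S'}g'^{-1}$ with $g,g'$ as short as possible. By \eqref{prefix}, the translates of $\Cyl_S$ by prefixes of a reduced word for $g'$ connect $x_S$ to $\Sigma_S(P')$. So $e\subset u\Cyl_S$ for some prefix $u$, and $|g|\le|u|\le|g'|$. By symmetry $|g'|\le|g|$. Hence $u=g'$, and $g=g'$ by (P4). Since $P,P'$ are not transverse, we are in case (i). Also $g\neq1$, as $x_S=o_D$ or $x_{S'}=o_{D'}$.

Let $a^{\pm1}$ be the last letter of a reduced word for $g$. By minimality, $a$ does not normalize $A_S$, so it lies in a large component $C$ of $\G-S$. The translates of $\Cyl_S$ by proper prefixes of this word form a connected set. It contains $x_S$ and $go_C=ga^{\mp1}o_C$, but not $e$. Since $e$ separates $x_S$ from $go_D$, we get $C\neq D$, so that $a\in D'$. The same argument in $T_{S'}$ shows that $a\notin D'$, a contradiction.
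\end{proof}

\begin{proof}[Proof of Theorem~\ref{finiteext}]
The complement of a quadrant is closed under taking medians. So the admissible vertices form a nonempty $E$-invariant median subalgebra of $\prod T_S$. It has finite intervals, and is therefore the vertex set of a CAT(0) cube complex $Y$ on which $E$ acts \cite{Rol}. Each hyperplane of $Y$ partitions the vertices in the same way as some edge of some $T_S$: take any tree edge separating the ends of an edge of $Y$ dual to it. If two hyperplanes cross, all four quadrants contain admissible vertices, so the corresponding edges are transverse.

Thus a $p$-cube $\sigma$ gives pairwise transverse edges $e_1,\dots,e_p$, lying in the trees of distinct separators, which we relabel $S_1,\dots,S_p$. In particular $Y$ is finite dimensional, and finite subgroups have nonempty convex fixed sets.

By (P3), the pointwise stabilizer of $\sigma$ in $\AG$ is a conjugate of some $A_\Delta$ with $\Delta\neq V$. It fixes each $e_j$, so $\Delta\subseteq S_j$ by (P2). Choose $v_j\in\lk(S_j)$. By Lemma~\ref{cross}(ii), the $v_j$ form a $p$-clique joined to $\Delta$. Hence $\omega(\Delta)\le\omega(\G)-p$. By induction, the stabilizer of $\sigma$ in $E$ has a model of dimension at most $\omega(\G)-p$.

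To apply Lemma~\ref{Luck}, it remains to prove cocompactness. A maximal cube is determined by its hyperplanes, so it suffices to show that there are finitely many $\AG$-orbits of tuples $(e_1,\dots,e_p)$ as above. Suppose that $e_j\subset\Cyl_{S_j}$ for all $j<i$, and let $g$ be the shortest element with $e_i\subset g\Cyl_{S_i}$. By transversality, $gN(A_{S_i})$ meets $N(A_{S_j})$. It therefore meets $A_{S_j}$, because $\lk(S_j)\subseteq S_i$. By (P4), $g\in A_{S_j}$, so $g$ fixes $e_j$ for all $j<i$. We may thus translate the tuple into $\prod_j\Cyl_{S_j}$. Finally, $A_{\lk S_j}$ acts cocompactly on $\Cyl_{S_j}$ and trivially on the other factors.
\end{proof}

\section{A classifying space for proper actions}

\begin{theorem}\label{upper}
The group $G$ has a model of dimension at most $d_G$.
\end{theorem}

\begin{proof}
Say that a normal subgroup $H$ of $G$ has \emph{height at most $d$} if every $E\le G$ containing $H$ with finite index has a model of dimension at most $d$. The trivial group has height $0$. Let $K\le H$ be normal in $G$, and suppose that for each such $E$ the group $E/K$ has a model of dimension at most $e$. Applying Lemma~\ref{Luck} to the action of $E$ on this model shows that the height of $H$ exceeds that of $K$ by at most $e$. We climb from $1$ to $G$ in this way.

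Let $H_j$ be the group $G_i$ generated by all $R_S$ with $|S|\le j$, and let $H_{-1}=1$. Graph symmetries permute these $R_S$, so $H_j$ is normal in $G$. By Lemma~\ref{triangular} and Proposition~\ref{step}, the maps $\rho_S$ with $|S|=j$ give a surjection $H_j\to\prod_{|S|=j}M_S^0$. Let $K_j$ be its kernel, and let $K_j'$ be the kernel of the composite map onto $\prod F_S$. These subgroups are also invariant under graph symmetries. We have
\[
H_{j-1}\le K_j\le K_j'\le H_j,\qquad K_j'/K_j\cong\prod_{|S|=j}L_S,\qquad H_j/K_j'\cong\prod_{|S|=j}F_S .
\]

Intersecting $K_j$ with the $G_i$ filters $K_j/H_{j-1}$ by subgroups of the $B_i$ with $|S_i|=j$. So this quotient is polycyclic, and the first step adds at most $\sum_{|S_i|=j}\rk B_i$ to the height.

The group $K_j'/K_j$ is a right-angled Artin group. By Theorem~\ref{finiteext}, the second step adds at most $\sum_{|S|=j}\omega(L_S)$.

For the third step, note that $G$ acts on $\prod_{|S|=j}\cK_S$. Graph symmetries permute the factors, $K_j'$ acts trivially, and $H_j$ acts cocompactly. The fixed set of a finite subgroup of $G/K_j'$ is a product, over the orbits of factors, of fixed sets of finite groups in single spines. It is therefore contractible. If $E$ contains $H_j$ with finite index, the stabilizer in $E/K_j'$ of a cell $\prod\sigma_S$ contains the right-angled Artin group $\prod(F_S)_{\sigma_S}$ as a normal subgroup of finite index. By Theorem~\ref{finiteext} and Lemma~\ref{Luck}, the third step adds at most $\sum_{|S|=j}f_S$, where $f_S$ is the largest value of $\dim\sigma+\omega((F_S)_\sigma)$. Here $f_S=0$ if only one component is active.

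We claim that
\[
f_S+\omega(L_S)\le c(S)-\sum_Dz_D .
\]
Suppose there are $a$ active and $b=k_S-a$ passive components. A small full component has $\omega_D=z_D=1$. If $a\ge2$, then $Z(\La)=\emptyset$. By \eqref{cell}, or by the bound $2m_S-3$ when $\epsilon_S=1$, we have
\[
f_S\le(a+m_S-2)\,\omega(\La)+\sum_D(\omega_D-z_D)-\epsilon_S ,
\]
and we add \eqref{LS}. If $a=1$, then $m_S=\epsilon_S$, and both sides of the claim equal $b\,\omega(\La)-|Z(\La)|$.

With Proposition~\ref{ranks}, this shows that $G_r$ has height at most
\[
t'-n(\G)+\sum_Sc(S)=d_G-t_X .
\]
If $G=U(\AG)$ we are done, since $G/G_r$ is finite. Otherwise use \eqref{top}, and let $H'/G_r$ be the subgroup of $T$ with identity diagonal blocks. It is nilpotent, with Hirsch length the number of pairs in $X$ with $x\le y$ and $y\not\le x$. Let $n_1,n_2,\dots$ be the sizes of the blocks. The group $G/H'$ acts on $\bigoplus\Z^{n_i}$ with finite kernel, permuting the summands, and its image contains $\prod GL_{n_i}(\Z)$. So the product of the well-rounded retracts is a model for $G/H'$, of dimension $\sum n_i(n_i-1)/2$. These last two steps together add $t_X$.
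\end{proof}

\section{Virtual cohomological dimension}

\subsection{Nilpotent subgroups}
The abelian subgroups of \cite{CCV,MV,DSW} are generated by Whitehead automorphisms with compatible supports. Ours is too, and the point is to make the choices consistently over all separators.

Fix a total order $\prec$ on $V$ such that $u\prec v$ whenever $u\le v$ and $v\not\le u$. Write $u\lhd v$ if $u\le v$ and $u\prec v$; this is transitive. Call $u$ \emph{leading} if there is no $v$ nonadjacent to $u$ with $u\lhd v$. Give the $i$th vertex weight $2^i$. For $S\in\cS$ and an active component $D$, let $K_{S,D}$ be the heaviest clique of size $\omega_D$ in $\La_D$. Let $K_S$ be the heaviest clique of size $\omega(\La)$ in $\La=\lk(S)$. It equals $K_{S,D}$ for one $D$, which we call the \emph{root} of $S$.

\begin{lemma}\label{leading}
\begin{enumerate}
\item If $D$ is large or is the root, then every vertex of $K_{S,D}$ is leading.
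\item The root is small if and only if $\epsilon_S=1$. A vertex $x$ fails to be leading if and only if $\lk(x)\in\cS$ and $\{x\}$ is not its root.
\item If $v$ is leading and $\{x\}$ is a component of $\G-\st(v)$, then $x\lhd v$. In particular $x$ is not leading.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $u\in K_{S,D}$ and $u\lhd w$ with $u,w$ nonadjacent. Then $\lk(u)\subseteq\lk(w)$, so $w\in\La$, and $w\in D$ if $D$ is large. Exchanging $u$ for $w$ gives a heavier clique of the same size, which is impossible.

(2) A small full component $x$ satisfies $x\le w$ for all $w\in\La$, and $w\not\le x$ if $w$ is in a large component. So the root is large whenever some large component is active. If $\{x\}$ is not the root, then $x\lhd w$ for $w\in K_S$, so $x$ is not leading. Conversely, if $x$ is not leading, then $\lk(x)\in\cS$ by Lemma~\ref{sep}(1), and $\{x\}$ is not the root by (1).

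(3) We have $x\le v$. If $v\prec x$, then $v\le x$ by the choice of order, and $v$ is not leading.
\end{proof}

For a leading vertex $v$ we now group the pieces of $v$ into \emph{blocks}. For each $S\in\cS$ with $v\in\lk(S)$, let $D$ be the component of $\G-S$ containing $v$. It is large or is the root. Apply one of the following rules.
\begin{enumerate}
\item[(R0)] If $v\in K_S$, do nothing.
\item[(R1)] If $v\in K_{S,D}$ and $D$ is not the root, join all pieces with boundary $S$ to one another.
\item[(R2)] If $v\notin K_{S,D}$, join all pieces with boundary $S$ to the piece $Q$ containing $K_{S,D}-\st(v)$.
\end{enumerate}
In (R2), the set $K_{S,D}-\st(v)$ is a nonempty clique of leading vertices. By Lemma~\ref{leading}(3) it lies in a large component of $\G-\st(v)$, so $Q$ is well defined. The boundary of $Q$ contains $S$, and does so properly because $Q$ meets $D$. A block is the union of the pieces in a class of the equivalence relation generated by these rules.

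Treat the separators in order of decreasing size. Then (R0) creates $p(v,S)$ blocks, (R1) creates one, and (R2) neither creates nor merges any. So the total number of blocks, over all leading vertices, is
\[
\sum_S\Big((k_S+m_S-1-\epsilon_S)\,\omega(\lk S)+\sum_{D\text{ large, not the root}}\omega_D\Big).
\]
Note that $\omega(\lk S)=1$ when $\epsilon_S=1$. Adding the small non-root components to the inner sum therefore turns the summand into $c(S)$. By Lemma~\ref{leading}(2), these components correspond bijectively to the non-leading vertices, all of which are noncentral. If $\beta(v)$ is the number of blocks of $v$, we conclude that
\begin{equation}\label{count}
\sum_{v\text{ leading, noncentral}}(\beta(v)-1)=\sum_Sc(S)-n(\G).
\end{equation}

\begin{lemma}\label{commute}
Let $v,w$ be leading, with blocks $P$ and $P'$ respectively. Then $(v,P)$ and $(w,P')$ commute in $\Out(\AG)$.
\end{lemma}

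\begin{proof}
This is clear if $v$ and $w$ are equal or adjacent, so assume they are not. By Lemma~\ref{leading}(3), some block $B$ of $v$ contains $w^{\pm1}$, and some block $B'$ of $w$ contains $v^{\pm1}$. Modulo inner automorphisms, $(v,B)$ is a product of the inverses of the other $(v,P)$, and likewise for $w$. So we may assume $P\neq B$ and $P'\neq B'$. Both automorphisms then fix $v$ and $w$, and it suffices to show that $P\cap P'=\emptyset$.

A component of $\G-\st(v)$ not containing $w$ misses $\st(w)$, and symmetrically. So if a piece of $v$ outside $B$ meets a piece of $w$ outside $B'$, the two pieces are equal. Suppose that there is such a common piece $Q$, and choose one whose boundary $S$ is maximal. Let $D_v$ and $D_w$ be the components of $\G-S$ containing $v$ and $w$.

If $D_v\neq D_w$, then one of them, say $D_v$, is not the root. By (R1) or (R2), all pieces of $v$ with boundary $S$ are in one block. These include $Q$ and the piece containing $w$, so $Q\subseteq B$, a contradiction.

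So $D_v=D_w=D$. Put $K=K_{S,D}$. If $v\in K$, then $w\notin K$ and $v\in K-\st(w)$, so (R2) gives $Q\subseteq B'$. Hence $v\notin K$, and similarly $w\notin K$. By (R2), the piece $Q_v$ of $v$ containing $K-\st(v)$ is outside $B$, and the piece $Q_w$ of $w$ containing $K-\st(w)$ is outside $B'$. Since $Q_v$ misses $\st(w)$, we have $K-\st(v)\subseteq K-\st(w)$. Thus $Q_v$ meets $Q_w$. This gives a common piece with boundary larger than $S$, a contradiction.
\end{proof}

For adjacent vertices $u\lhd v$, let $\tau_{u,v}$ be the twist $u\mapsto uv$. There are $t(\G)$ of these. By \eqref{twistX}, $v\in X$, so $v$ is leading.

\begin{lemma}\label{refine}
If $u\lhd v$ are adjacent and $u$ is leading, then each block of $v$ lies in a block of $u$.
\end{lemma}

\begin{proof}
As $\st(u)\subseteq\st(v)$, each piece of $v$ lies in a piece of $u$. Consider the rule applied to $v$ at a separator $S$, with $v\in D$. We have $u\notin S$, since $u$ has no neighbor in a piece of $v$.

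If $u\notin\lk(S)$, choose $s\in S-\st(u)$. Every piece of $v$ involved in the rule contains a neighbor of $s$, so lies in the piece of $u$ containing $s$.

If $u\in\lk(S)$, then $u\in D$, and $u,v$ have the same pieces with boundary $S$. If (R1) applies to $v$, then $D$ is not the root, so these pieces are also joined for $u$. If (R2) applies to $v$, then $u\notin K_{S,D}$, as otherwise $v$ would enlarge this clique. So (R2) applies to $u$, and $K_{S,D}-\st(u)\supseteq K_{S,D}-\st(v)$.
\end{proof}

For leading $v$, let $\widetilde\Pi_v\le\Aut(\AG)$ be the free abelian group with basis the $(v,P)$, for blocks $P$, and the twists $\tau_{u,v}$. For other $v$ let it be trivial. Let $\Pi\le G^0$ be generated by the images $\Pi_v$ of these groups.

\begin{proposition}\label{lower}
The group $\Pi$ is torsion-free nilpotent of Hirsch length $d_G$. If $G=U(\AG)$, it is abelian.
\end{proposition}

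\begin{proof}
By Lemma~\ref{commute} we need only examine commutators involving a twist $\tau=\tau_{u,v}$.

If $y\neq u$, then $\tau$ commutes with $(y,P)$. Indeed, if $u\in\lk(y)$, then $v\in\st(y)$, and $(y,P)$ fixes both $u$ and $v$. If $u\notin\st(y)$, then either $v$ commutes with $y$ and is fixed, or $u$ and $v$ lie in the same large component of $\G-\st(y)$. Two twists commute unless they have the form $\tau_{x,u}$ and $\tau_{u,v}$, in which case $\tau\tau_{x,u}\tau^{-1}=\tau_{x,u}\tau_{x,v}$. Finally, for a block $P$ of $u$,
\[
\tau\,(u,P)\,\tau^{-1}=(u,P)\,\eta,\qquad\eta(x)=v^{1_P(x)}\,x\,v^{-1_P(x^{-1})}.
\]
By Lemma~\ref{refine}, the part of $P$ outside $\lk(v)^{\pm1}$ is a union of blocks of $v$. A vertex $x\in\lk(v)$ moved by $\eta$ is a small component of $\G-\st(u)$, so $x\lhd u$. Thus $\eta$ is a product of generators $(v,P')$ and $\tau_{x,v}^{\pm1}$ with $x\prec u$.

Order the generators of $\Pi$ first by their multiplier $v$. For fixed $v$, list the $\tau_{u,v}$ by decreasing $u$, and then the $(v,P)$. The commutator of any two generators lies in the subgroup generated by those later than both. Hence the final segments of the list generate a central series, and $\Pi$ is nilpotent.

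Let $v_1\prec\dots\prec v_l$ be the vertices, and suppose that $y_1\cdots y_l$ is conjugation by $g$, where $y_i\in\widetilde\Pi_{v_i}$. We claim that each $y_i$ is conjugation by a power of $v_i$. On $H_1(\AG)$ we have $y_i(x)=x+f_i(x)v_i$, with $f_i$ supported on the vertices preceding $v_i$, by Lemma~\ref{leading}(3). Working modulo $v_{i+1},\dots,v_l$ shows inductively that $f_i=0$. So $y_i(x)=v_i^{n_i(x)}xv_i^{-n_i(x)}$ for each vertex $x$. The product sends $x$ to $hxh^{-1}$, where $v_i$ has exponent sum $n_i(x)$ in $h$, and $g^{-1}h\in A_{\st(x)}$. For every $x\notin\st(v_i)$, then, $n_i(x)$ is the exponent sum of $v_i$ in $g$. This proves the claim.

It follows that $\Pi$ is an iterated extension of the groups $\Pi_v$. It also follows that $\Pi_v$ is the quotient of $\widetilde\Pi_v$ by the product of all the $(v,P)$. So each $\Pi_v$ is free abelian, and by \eqref{count} their ranks add up to $d_G$.
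\end{proof}

\begin{theorem}\label{main}
Let $\G$ be any finite graph, and let $G$ be $\Out(\AG)$ or $U(\AG)$. Then $\vcd G=d_G$. The group $G$ has a cocompact classifying space for proper actions of dimension $d_G$, and a torsion-free nilpotent subgroup of Hirsch length $d_G$. For $G=U(\AG)$, this subgroup is free abelian.
\end{theorem}

\begin{proof}
The group $G$ is virtually torsion-free \cite{CV}. Its vcd is at most the dimension of any model, and at least the Hirsch length of any polycyclic subgroup. Apply Theorem~\ref{upper} and Proposition~\ref{lower}.
\end{proof}

Cocompactness implies that $G$ has finitely many conjugacy classes of finite subgroups. Also, for $G=U(\AG)$ the group $\Pi$ is generated by Whitehead automorphisms. So $\vcd U(\AG)$ always equals the \emph{principal rank} of Millard and Vogtmann \cite{MV}, the largest rank of an abelian subgroup generated by such automorphisms.

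\subsection{Relative automorphism groups}

\begin{corollary}\label{relative}
For all families $\mathcal G,\mathcal H$ of special subgroups, $\Out(\AG;\mathcal G,\mathcal H^t)$ contains a torsion-free nilpotent subgroup whose Hirsch length is its vcd.
\end{corollary}

\begin{proof}
It suffices to treat the finite index subgroups $\Out^0(\AG;\mathcal G,\mathcal H^t)$, which we call relative groups. We use three known facts.
\begin{enumerate}
\item A relative group has a finite index subgroup with a finite classifying space \cite{DW}, and the rational and integral cohomological dimensions of this subgroup agree \cite[Section 4]{DSW}.
\item The kernel and image of the restriction of a relative group to an invariant special subgroup are relative groups \cite[Theorem E]{DW}.
\item Given $\G$ and $\mathcal G$, there is a graph $\widehat\G\supseteq\G$ such that $\Out^0(A_{\widehat\G})$ preserves $\AG$ and restricts onto $\Out^0(\AG;\mathcal G)$ \cite[Section 3]{DW}.
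\end{enumerate}
Rational cohomological dimension is additive in extensions of groups with finite classifying spaces \cite[Theorem 5.5]{Bie}. So by (1), the vcd is additive in the exact sequences of (2), as observed in \cite{DSW}. Hirsch length is additive as well. Therefore, if a nilpotent subgroup attains the vcd of the middle group, its intersection with the kernel attains the vcd of the kernel, and its image attains the vcd of the image.

Apply Theorem~\ref{main} to the graph given by (3) for the family $\mathcal G\cup\mathcal H$, and pass to the image $\Out^0(\AG;\mathcal G\cup\mathcal H)$. Then pass in turn to the kernels of the restrictions to the members of $\mathcal H$. Finally, take a torsion-free subgroup of finite index.
\end{proof}

\subsection{Two-dimensional groups}
We return to the graphs of \cite{CCV}. Let $a_S$ be the number of components of $\G-S$ that meet $\lk(S)$.

\begin{theorem}\label{twodim}
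Let $\G$ be connected and triangle-free, with at least two edges and with $\ell$ leaves. If $\G$ is not a star, then the largest rank of a free abelian subgroup of $\Out(\AG)$ is
\[
\vcd\Out(\AG)=\ell-|V|+\sum_{S\in\cS}(k_S+m_S+a_S-2-\epsilon_S).
\]
If $\G$ is a star, then the vcd is $3\ell-3$ and the largest rank is $3\ell-4$.
\end{theorem}

\begin{proof}
Separators are nonempty, so their links have no edges. The twists $\tau_{u,v}$ are those with $u$ a leaf, so $t(\G)=\ell$. The values of the vcd now follow from \eqref{formula}.

If $\G$ is not a star and $u$ is a leaf attached to $v$, then $v$ has a neighbor $w$ which is not a leaf, and $u\lhd w$. So $u$ is not leading and $\Pi_u$ is trivial. The commutator calculations in Proposition~\ref{lower} then show that $\Pi$ is abelian.

If $\G$ is a star, exactly one leaf is leading. Omitting its twist from the generators of $\Pi$ leaves an abelian group of rank $3\ell-4$. For the upper bound, recall from \cite{CCV} that $\Out(\AG)\cong\Z^\ell\rtimes(\Z/2\times\Out(F_\ell))$. An abelian subgroup of rank $3\ell-3$ would meet $\Z^\ell$ in rank $\ell$, and its image in $\Out(F_\ell)$ would have rank $2\ell-3$. A finite index subgroup of this image would act trivially on $H_1(F_\ell)$. But the kernel of $\Out(F_\ell)\to GL_\ell(\Z)$ is trivial for $\ell=2$, and has cohomological dimension $2\ell-4$ for $\ell\ge3$ \cite{BBM}.
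\end{proof}

For graphs with triangles, we do not determine the largest rank of an abelian subgroup of $\Out(\AG)$.

\subsection{Examples}

\begin{example}
Let $\G$ be a tree with $e$ edges which is not a star. The separators are the single interior vertices. One of valence $\delta$ with $\lambda$ leaves attached has $c(S)=2\delta+\lambda-2$. The numbers $\delta-1$ add up to $e-1$, so the vcd is $e+2\ell-3$. This recovers the theorem of Bux, Charney and Vogtmann \cite{BuxCV}.
\end{example}

\begin{example}
Take the complete bipartite graph on sets $I$ and $J$, of sizes $p,q\ge2$, and attach a leaf to each vertex of $J$. For this family, the bounds in \cite[Section 7]{CCV} are $3q+2p-3$ and $2pq+2q-3$. The separators are $I$, $J$ and the single vertices of $J$, with $c(S)$ equal to $2q-2$, $3p-3$ and $3$ respectively. Since $t(\G)=q$ and $n(\G)=p+2q$, the vcd is $4q+2p-5$. By Theorem~\ref{twodim}, it is attained by a free abelian subgroup.
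\end{example}

\begin{thebibliography}{99}
\bibitem{AM} Y. Antol\'in and A. Minasyan, \emph{Tits alternatives for graph products}, J. Reine Angew. Math. 704 (2015).
\bibitem{AGMP} P. Ardaiz Gal\'e and C. Mart\'inez P\'erez, \emph{The McCullough-Miller complex for right angled Artin groups}, arXiv:2506.03377.
\bibitem{Ash} A. Ash, \emph{Small-dimensional classifying spaces for arithmetic subgroups of general linear groups}, Duke Math. J. 51 (1984).
\bibitem{BBM} M. Bestvina, K.-U. Bux and D. Margalit, \emph{Dimension of the Torelli group for $\Out(F_n)$}, Invent. Math. 170 (2007).
\bibitem{Bie} R. Bieri, \emph{Homological dimension of discrete groups}, Queen Mary College Mathematics Notes.
\bibitem{BCV1} C. Bregman, R. Charney and K. Vogtmann, \emph{Outer space for RAAGs}, Duke Math. J. 172 (2023).
\bibitem{BCV2} C. Bregman, R. Charney and K. Vogtmann, \emph{Finite groups of untwisted outer automorphisms of RAAGs}, arXiv:2308.09222.
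\bibitem{BuxCV} K.-U. Bux, R. Charney and K. Vogtmann, \emph{Automorphisms of two-dimensional RAAGs and partially symmetric automorphisms of free groups}, Groups Geom. Dyn. 3 (2009).
\bibitem{CCV} R. Charney, J. Crisp and K. Vogtmann, \emph{Automorphisms of 2-dimensional right-angled Artin groups}, Geom. Topol. 11 (2007).
\bibitem{CSV} R. Charney, N. Stambaugh and K. Vogtmann, \emph{Outer space for untwisted automorphisms of right-angled Artin groups}, Geom. Topol. 21 (2017).
\bibitem{CV} R. Charney and K. Vogtmann, \emph{Finiteness properties of automorphism groups of right-angled Artin groups}, Bull. Lond. Math. Soc. 41 (2009).
\bibitem{Cor1} G. Corrigan, \emph{Realising VCD for untwisted automorphism groups of RAAGs}, arXiv:2501.03900.
\bibitem{Cor2} G. Corrigan, \emph{Outer space and finiteness properties for symmetric automorphisms of RAAGs, and generalisations}, arXiv:2503.05527.
\bibitem{CuV} M. Culler and K. Vogtmann, \emph{Moduli of graphs and automorphisms of free groups}, Invent. Math. 84 (1986).
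\bibitem{DSW} M. Day, A. Sale and R. Wade, \emph{Calculating the virtual cohomological dimension of the automorphism group of a RAAG}, Bull. Lond. Math. Soc. 53 (2021).
\bibitem{DW} M. Day and R. Wade, \emph{Relative automorphism groups of right-angled Artin groups}, J. Topol. 12 (2019).
\bibitem{Gil} N. Gilbert, \emph{Presentations of the automorphism group of a free product}, Proc. London Math. Soc. 54 (1987).
\bibitem{Gui} V. Guirardel, \emph{C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).
\bibitem{GL1} V. Guirardel and G. Levitt, \emph{The outer space of a free product}, Proc. Lond. Math. Soc. 94 (2007).
\bibitem{GL2} V. Guirardel and G. Levitt, \emph{Deformation spaces of trees}, Groups Geom. Dyn. 1 (2007).
\bibitem{HK} S. Hensel and D. Kielak, \emph{Nielsen realisation by gluing: limit groups and free products}, Michigan Math. J. 67 (2018).
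\bibitem{HK2} S. Hensel and D. Kielak, \emph{Nielsen realisation for untwisted automorphisms of right-angled Artin groups}, Proc. Lond. Math. Soc. 117 (2018).
\bibitem{Lau} M. Laurence, \emph{A generating set for the automorphism group of a graph group}, J. London Math. Soc. 52 (1995).
\bibitem{Luck1} W. L\"uck, \emph{The type of the classifying space for a family of subgroups}, J. Pure Appl. Algebra 149 (2000).
\bibitem{Luck2} W. L\"uck, \emph{Survey on classifying spaces for families of subgroups}, Progr. Math. 248, Birkh\"auser, 2005.
\bibitem{MV} B. Millard and K. Vogtmann, \emph{Cube complexes and abelian subgroups of automorphism groups of RAAGs}, arXiv:1902.00871.
\bibitem{PS} A. Parra and P. Scheffler, \emph{Characterizations and algorithmic applications of chordal graph embeddings}, Discrete Appl. Math. 79 (1997).
\bibitem{Rol} M. Roller, \emph{Poc sets, median algebras and group actions}, Habilitationsschrift, Regensburg, 1998.
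\end{thebibliography}

\end{document}
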